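\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\ph}{{}^p h}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\NP}{\mathsf{NP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
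\DeclareMathOperator{\nul}{null}

\title{Decomposition Numbers and $p$-Kazhdan--Lusztig\\ Polynomials are PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that computing the decomposition numbers of the symmetric groups is $\PSPACE$-complete, and that for every fixed prime $p$ it is $\PSPACE$-hard to decide whether a $p$-Kazhdan--Lusztig polynomial of type $A$ equals the ordinary one. Hence, unless $\PP=\PSPACE$, crystals and charge statistics have no analogue for tilting or simple modules in positive characteristic, even if signs are allowed. The proof encodes a computation in an exponentially large intersection form on a Schubert variety.
\end{abstract}

\section*{Introduction}

In characteristic zero, the basic multiplicities of representation theory count explicit objects. Weight multiplicities of $GL_n$ count tableaux. Lusztig's $q$-analogues \cite{Lus}, which record the stalks of intersection cohomology sheaves on the affine Grassmannian, count the same tableaux according to their charge \cite{LS}. Patimo \cite{Pat} explained the charge by wall crossing for hyperbolic localization, and proposed this as a method for extracting combinatorial formulas from the geometry of Schubert varieties. Charges are also known in type $C$, see \cite{PT,CKL}.

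The same geometry governs representations in characteristic $p$. The intersection cohomology sheaves are replaced by parity sheaves \cite{JMW}, whose stalks are recorded by the $p$-Kazhdan--Lusztig polynomials $\ph_{x,w}(v)$. On the affine Grassmannian of $GL_n$ these are $q$-analogues of the weight multiplicities of the tilting modules \cite{JMW2}. In general they determine the characters of the tilting and simple modules, and the decomposition numbers $[S^\lambda:D^\mu]$ of the symmetric groups \cite{RW}. It is natural to look for a set playing the role of the crystal, and for a statistic playing the role of the charge. For the numbers $[S^\lambda:D^\mu]$, finding any combinatorial rule is a central open problem of modular representation theory.

In this paper we show that, under a standard assumption of complexity theory, no such rule exists. We use the following meaning of the word ``rule'' (cf. \cite{Pak}). Permutations are given in one-line notation, while partitions, weights and primes are given in unary.

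\begin{introdef}
An integer valued function has a \emph{positive formula} if it counts objects of polynomial size that can be recognized in polynomial time, i.e. if it lies in $\#\mathsf P$. It has a \emph{signed formula} if it is a difference of two such functions, i.e. if it lies in $\mathsf{GapP}$.
\end{introdef}

The charge gives a positive formula for the coefficients of the Kostka--Foulkes polynomials. The coefficients of the ordinary Kazhdan--Lusztig polynomials $h_{x,w}(v)$ have a signed formula \cite{Bre}. Recall that $\NP\subseteq\PP\subseteq\PSPACE$, and that both inclusions are expected to be strict.

\begin{introthm}\label{thmA}
Fix a prime $p$. Given $x<w$ in a symmetric group $S_N$, it is $\PSPACE$-hard to decide whether $\ph_{x,w}=h_{x,w}$. It is also $\PSPACE$-hard to decide whether the coefficient of $v^0$ in $\ph_{x,w}$ is nonzero, and to compute $\ph_{x,w}(1)$.
\end{introthm}

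\begin{introthm}\label{thmB}
Given a prime $p$, partitions $\lambda,\mu$ with $\mu$ $p$-regular, and an integer $k$ in binary, it is $\PSPACE$-complete to decide whether $[S^\lambda:D^\mu]\geq k$ in characteristic $p$. The same holds for the decomposition numbers $[\nabla(\lambda):L(\mu)]$ of $GL_N$, even when $p>N$.
\end{introthm}

These two theorems are unconditional. They have the following consequence.

\begin{introcor}\label{corC}
Unless $\PP=\PSPACE$, none of the following has a signed formula:
\begin{enumerate}
\item the $p$-Kazhdan--Lusztig polynomials of the symmetric groups, for any fixed prime $p$;
\item the decomposition numbers of the symmetric groups;
\item the weight multiplicities of the tilting modules $T(\lambda)$, or of the simple modules $L(\lambda)$, of the general linear groups.
\end{enumerate}
In (2) and (3) the characteristic is part of the input. A positive formula in (1) would imply $\NP=\PSPACE$.
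\end{introcor}

The proofs pass through certain plane graphs that we call \emph{networks}. A network $\calN$ has $n$ marked \emph{ports}, and it defines a symmetric integer matrix $\Gamma(\calN)$ of size $2^n$. We write $\nul_p$ for the nullity modulo $p$. Under a connectivity condition, called \emph{tightness}, this matrix is an intersection form on a Schubert variety.

\begin{introthm}\label{thmD}
From a tight network $\calN$ one can compute in polynomial time two permutations $x<w$ such that, for every prime $p$,
\[\ph_{x,w}(v)=h_{x,w}(v)+\nul_p\Gamma(\calN).\]
The integer $h_{x,w}(1)$ can also be computed in polynomial time.
\end{introthm}

We then show that, modulo $p$, the matrix $\Gamma(\calN)$ can be made to encode the configuration graph of a Turing machine.

The closest earlier work is due to Williamson \cite{Wil}. He realized numbers from Schubert calculus as $1\times1$ intersection forms, and deduced that torsion primes grow exponentially. We follow his idea of programming an intersection form and then passing to representations by a theorem of Soergel \cite{Soe}. We need two further things. The form must be exponentially large, and no other intersection form may contribute, so that its rank can be read off from a single polynomial. Our varieties generalize the Kashiwara--Saito singularity \cite{KS}. The gadgets in Section~\ref{sec3} are in the tradition of Valiant's work on permanents and matchgates \cite{Val,Val2}. Complexity theory was used to rule out a positive formula for the squares of the ordinary characters of $S_n$ in \cite{IPP}; those characters do have signed formulas. To our knowledge, signed formulas had not been excluded for any of the numbers in Corollary~\ref{corC}.

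\subsection*{Applications and future work}

Signed formulas are closed under sums with exponentially many terms and under products with polynomially many factors \cite{FFK}. So Corollary~\ref{corC} also excludes every expression for decomposition numbers which is assembled in this way from Kazhdan--Lusztig polynomials and Littlewood--Richardson coefficients. Any such correction of Lusztig's character formula, valid for all $p>N$, would imply $\PP=\PSPACE$. For the same reason, the method of \cite{Pat} cannot yield an efficiently computable charge for tilting modules: already the underlying set is missing.

In Theorem~\ref{thmB} the prime grows with the partitions. We do not know whether the statement holds for one fixed prime, although Theorem~\ref{thmA} does. Our results concern formulas which are uniform in the rank. They give no obstruction in characteristic zero, where the forms we construct are always nondegenerate.

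\section{Parity Sheaves and Transversal Slices}

\subsection{The $p$-Kazhdan--Lusztig Polynomials}

Let $B\subset GL_N(\bbC)$ be a Borel subgroup. For $w\in S_N$ let $C_w$ be the Bruhat cell in the flag variety, and let $X_w$ be its closure. Let $\Bbbk$ be a field of characteristic $p\geq0$. A complex of sheaves of $\Bbbk$-vector spaces, constructible along the cells, is \emph{parity} if it is a direct sum of complexes whose $*$- and $!$-restrictions to the cells live in degrees of a single parity.

We recall the following from \cite[\S2, \S4.1]{JMW}. There is a unique indecomposable parity complex $\calE_w$ with support $X_w$ which extends $\Bbbk_{C_w}[\ell(w)]$. If $U\subseteq X_w$ is an open union of cells, the restrictions $\calE_y|_U$ for $C_y\subseteq U$ are indecomposable, and every parity complex on $U$ is a direct sum of their shifts. One sets
\[\ph_{x,w}(v)=\sum_i\dim H^{-\ell(x)-i}(\calE_w)_x\,v^i.\]
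For $p=0$ this is the Kazhdan--Lusztig polynomial $h_{x,w}$, which has no constant term if $x<w$.

Let $U^-$ be the unipotent radical of the opposite Borel subgroup. For $x\leq w$, the \emph{slice} $Y_{x,w}$ is the intersection of $X_w$ with the affine space $(U^-\cap xU^-x^{-1})xB/B$, whose origin $xB$ we denote by $0$. The slice is irreducible and it meets the cells $C_y$ with $x\leq y\leq w$. An open neighborhood of $C_x$ in $X_w$ is isomorphic to $C_x\times Y_{x,w}$, compatibly with the cells.

\begin{prop}\label{parity}
Let $x<w$ and $d=\dim Y_{x,w}$. Let $\pi:X\to Y_{x,w}$ be a resolution of singularities with the following properties.
\begin{enumerate}
\item The integral cohomology of each fiber is free and lives in even degrees.
\item The map $\pi$ is small over $Y_{x,w}\setminus\{0\}$.
\item The fiber $F=\pi^{-1}(0)$ has pure dimension $d/2$.
\end{enumerate}
Let $\Gamma$ be the matrix of intersection numbers in $X$ of the components of $F$. Then
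\[\ph_{x,w}(v)=\sum_j\dim H^j(F)\,v^{d-j}-\rk_p\Gamma=h_{x,w}(v)+\nul_p\Gamma.\]
\end{prop}
\begin{proof}
Since $\pi$ is semismall, $\pi_*\Bbbk[d]$ is a self-dual perverse sheaf. By (2) it agrees with $\IC(Y_{x,w},\Bbbk)$ away from $0$. Let $U$ be the union of the cells $C_y$ with $x\leq y\leq w$, and let $U'=U\setminus C_x$. The perverse sheaves $\IC(U',\Bbbk)$ on $U'$ and $\Bbbk[\ell(x)]\boxtimes\pi_*\Bbbk[d]$ on $C_x\times Y_{x,w}$ agree on the overlap. So they glue to a perverse sheaf $K$ on $U$, constructible along the cells. By (1) and self-duality, $K$ is parity.

The restriction $K|_{U'}$ is indecomposable with full support. Hence $K$ is the direct sum of $\calE_w|_U$ and of some copies of $\Bbbk_{C_x}[\ell(x)]$. The number of copies is the rank of the composition pairing between the maps from and to $\Bbbk_{C_x}[\ell(x)]$. This pairing can be computed on the slice, where it is the intersection form $\Gamma$ reduced modulo $p$ \cite[\S3]{JMW}. Taking stalks at $x$ gives the first equality. For $p=0$ the constant term vanishes, so $\Gamma$ is nondegenerate over $\mathbb Q$. The second equality follows.
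\end{proof}

\subsection{Slices from Points in the Plane}

Let $\calP\subset\bbR^2$ be a finite set in which no two points share a coordinate. We write $u\prec u'$ if both coordinates of $u$ are smaller than those of $u'$. In this case $R(u,u')$ denotes the closed axis-parallel rectangle with corners $u$ and $u'$. To each $u\in\calP$ we attach a nonzero vector space $V_u$, and we set
\[V=\bigoplus_uV_u,\qquad N=\dim V,\qquad \mathbb A=\bigoplus_{u\prec u'}\Hom(V_u,V_{u'}).\]
We write $A_{u,u'}$ for the components of $A\in\mathbb A$.

A point $z\in\bbR^2$ is \emph{generic} if it shares no coordinate with a point of $\calP$. It divides $\calP$ into four quadrants $SW,NW,NE,SE$. For $u\in SW$ and $u'\in NE$ let
\begin{equation}\label{Sz}
S_z(u,u')=\sum_{r\geq0}\ \sum_{\substack{u\prec u_1\prec\dots\prec u_r\prec u'\\u_1,\dots,u_r\in NW}}(-1)^rA_{u_r,u'}\cdots A_{u_1,u_2}A_{u,u_1},
\end{equation}
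where the term with $r=0$ is $A_{u,u'}$. These blocks form a linear map $S_z(A):V_{SW}\to V_{NE}$.

\begin{lemma}\label{slice}
Let $\Omega\subseteq\mathbb A$ be defined by conditions $\rk S_z(A)\leq\rho_z$, for some generic points $z$ and integers $\rho_z\geq0$. If $\Omega$ is irreducible, then $\Omega=Y_{x,w}$ for permutations $x\leq w$ in $S_N$ which can be computed in polynomial time.
\end{lemma}
\begin{proof}
Replace each $u$ by $\dim V_u$ points on a tiny segment of slope $-1$, corresponding to a basis of $V_u$. This does not change $\mathbb A$. Let $F_\alpha$ be spanned by the points with first coordinate less than $\alpha$, and $E_\beta$ by those with second coordinate less than $\beta$. If $B$ is the stabilizer of the flag $E$, then $F=xE$ for a permutation $x$, and $U^-\cap xU^-x^{-1}=1+\mathbb A$.

Let $z=(\alpha,\beta)$. The map $F_\alpha\to V/E_\beta$ induced by $1+A$ goes from $V_{SW}\oplus V_{NW}$ to $V_{NE}\oplus V_{NW}$. Its block on $V_{NW}$ is invertible, and $S_z(A)$ is the Schur complement of this block. Therefore
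\[\dim\big((1+A)F_\alpha\cap E_\beta\big)=\dim V_{SW}-\rk S_z(A).\]
So our conditions define a closed $B$-stable subset of the flag variety, and $\Omega$ is a finite union of slices $Y_{x,y}$. Being irreducible, it is a single slice $Y_{x,w}$. The permutations above $x$ which satisfy the conditions then form the interval $[x,w]$. We find $w$ by starting at $x$ and moving to Bruhat covers which satisfy the conditions for as long as possible.
\end{proof}

\section{Networks and Schubert Varieties}

\subsection{Networks}

\begin{definition}
A \emph{network} $\calN$ is a plane graph, with multiple edges allowed but no loops, together with the following data.
\begin{itemize}
\item Each vertex $u$ has a \emph{capacity} $c(u)\geq1$ and a variable $\xi_u$.
\item Each edge $e$ has a linear form $\ell_e=m\xi_u+\xi_{u'}$, where $u,u'$ are its ends in some order and $m\geq1$ is an integer, written in binary and called its \emph{weight}.
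\item There are $n\geq0$ disjoint closed discs, called \emph{ports}. The $i$-th port meets the graph exactly in three vertices $\tau_{i1},\tau_{i2},\tau_{i3}$ on its boundary, called its \emph{terminals}.
\end{itemize}
The network is \emph{unweighted} if all weights are $1$.
\end{definition}

We write $\int$ for the coefficient of $\prod_u\xi_u^{c(u)}$ in a polynomial. For $j\in\{1,2,3\}^n$ we set
\begin{equation}\label{fj}
f_\calN(j)=\int\prod_e\ell_e\ \prod_{i=1}^n\prod_{k\neq j_i}\xi_{\tau_{ik}}.
\end{equation}
This is a weighted count of \emph{assignments}. In an assignment every edge is given to one of its ends, the $i$-th port gives one unit to each terminal other than $\tau_{ij_i}$, and each vertex $u$ receives exactly $c(u)$ units. The matrix of the network is
\begin{gather*}
\Gamma(\calN)=\sum_jf_\calN(j)\,M_{j_1}\otimes\dots\otimes M_{j_n},\\
M_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
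M_2=\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad
M_3=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\end{gather*}

Let $S$ be a set of vertices. Let $e(S)$ be the number of edges with at least one end in $S$, and let $c(S)=\sum_{u\in S}c(u)$. Let $\delta_i(S)$ be $0,1,1,2$ according as $S$ contains $0,1,2,3$ terminals of the $i$-th port. We set
\[\sigma(S)=e(S)+\sum_i\delta_i(S)-c(S).\]

\begin{definition}
A nonempty network is \emph{tight} if $\sigma(S)=0$ when $S$ is the set of all vertices, and $\sigma(S)>0$ for every other nonempty $S$.
\end{definition}

\begin{lemma}\label{weights}
Subdividing an edge of weight $1$ by a vertex of capacity $1$ preserves $f_\calN$ and tightness. Every tight network can be transformed in polynomial time into an unweighted tight network with the same function $f_\calN$.
\end{lemma}
\begin{proof}
We use two substitutions for an edge with form $m\xi_u+\xi_{u'}$.

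If $m=m_1m_2$, we replace the edge by a new vertex $y$ of capacity $1$ and two edges with forms $m_1\xi_u+\xi_y$ and $m_2\xi_y+\xi_{u'}$. The coefficient of $\xi_y$ in their product is $m\xi_u+\xi_{u'}$.

If $m=m_1+m_2$, we replace it by new vertices $y,y'$ of capacities $1,2$ and four edges with forms
\[\xi_u+\xi_y,\qquad m_1\xi_y+\xi_{y'},\qquad m_2\xi_y+\xi_{y'},\qquad \xi_{y'}+\xi_{u'}.\]
The coefficient of $\xi_y\xi_{y'}^2$ in their product is again $m\xi_u+\xi_{u'}$.

Let $J$ be the set of new vertices, and write $[u]$ for $1$ if $u\in S$ and for $0$ otherwise. The old edge contributed $\max([u],[u'])$ to $\sigma(S)$. The new edges and vertices contribute $[u]+[u']$ if $S\cap J=\emptyset$, and $1$ if $J\subseteq S$. In the second substitution they contribute $2+[u']$ if $S\cap J=\{y\}$, and $1+[u]$ if $S\cap J=\{y'\}$. So the contribution never decreases, and it is unchanged if $S$ is everything. It increases if $\emptyset\neq S\subseteq J$, and if $S$ contains all old vertices but not all of $J$. Hence tightness is preserved.

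Using the binary expansion, an edge of weight $m$ is removed in $O(\log m)$ substitutions.
\end{proof}

\subsection{Drawings}

We now turn an unweighted network into a set $\calP$ of points. The vertices become points, and the edges become \emph{arrows} $u\to u'$ with $u\prec u'$. Each port contributes two \emph{auxiliary} points $o,o'$ and five more arrows
\[\tau\to o,\qquad o\to\tau',\qquad o'\to\tau'',\qquad o'\to\tau',\qquad \tau\to\tau'',\]
where $\tau,\tau',\tau''$ are its terminals in some order. Up to translation, scaling and a small perturbation, these points are placed at
\[\tau=(0,10),\quad o=(10,30),\quad \tau'=(30,40),\quad o'=(20,0),\quad \tau''=(40,20).\]
We call $[10,30]^2$ the \emph{square} of the port, and a generic point near $(25,15)$ its \emph{center}.

\begin{center}
\begin{tikzpicture}[scale=0.11]
\fill[black!12] (0,10) rectangle (10,30);
\fill[black!12] (10,30) rectangle (30,40);
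\fill[black!12] (20,0) rectangle (30,40);
\fill[black!12] (0,10) rectangle (40,20);
\fill[black!12] (20,0) rectangle (40,20);
\fill[black!12] (10,10) rectangle (30,30);
\fill[black!12] (0,10) rectangle (3,33);
\fill[black!12] (7,35) rectangle (30,40);
\fill[black!12] (35,-10) rectangle (40,20);
\tikzset{pt/.style={circle,fill,inner sep=1.4pt}}
\node[pt,label=left:$\tau$] (a) at (0,10) {};
\node[pt,label=below right:$o$] (o) at (10,30) {};
\node[pt,label=right:$\tau'$] (b) at (30,40) {};
\node[pt,label=below:$o'$] (oo) at (20,0) {};
\node[pt,label=right:$\tau''$] (c) at (40,20) {};
\node[pt] (s) at (3,33) {}; \node[pt] (ss) at (7,35) {}; \node[pt] (r) at (35,-10) {};
\draw[->] (a)--(o); \draw[->] (o)--(b); \draw[->] (oo)--(c);
\draw[->] (oo)--(b); \draw[->] (a)--(c);
\draw[->,dotted,thick] (a)--(s); \draw[->,dotted,thick] (ss)--(b);
\draw[->,dotted,thick] (r)--(c);
\end{tikzpicture}
\end{center}

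The \emph{shaded rectangles} are the rectangles $R(u,u')$ of all the arrows and the squares of the ports. A generic point is \emph{free} if it lies in no shaded rectangle.

\begin{definition}\label{drawing}
Such a placement is a \emph{drawing} of the network if the following holds.
\begin{enumerate}
\item A vertex with both incoming and outgoing arrows has capacity $1$.
\item The rectangle of an arrow contains no points of $\calP$ except its ends. The square of a port contains none except $o$.
\item The center of a port lies in no rectangle of an arrow other than $o'\to\tau''$, $o'\to\tau'$ and $\tau\to\tau''$, and in no other square.
\item If $u\prec u'$ is not an arrow and $R(u,u')$ contains no third point of $\calP$, then it contains a free point.
\end{enumerate}
\end{definition}

\begin{lemma}\label{draw}
Every unweighted network has a subdivision which admits a drawing. Both can be computed in polynomial time.
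\end{lemma}
\begin{proof}
Subdivide each edge twice, contract each port to a point, and draw the resulting plane graph on a grid of polynomial size \cite{FPP}. Inside a small box around each vertex we put a standard picture. For a vertex $u$ which is not a terminal, this is a \emph{star}: it has one arrow into $u$ for each edge at $u$, and these arrows start on a short segment of slope $-1$. For a port it is the figure above. There each dotted arrow stands for all the edges at that terminal, and their loose ends lie on very short segments of slope $-1$ near $(3,33)$, $(7,35)$ and $(35,-10)$. All loose ends can be reached from outside the shaded part of the picture.

We join the loose ends by disjoint polygonal arcs which follow the edges of the graph and stay outside the shaded parts. We let each arc continue the arrow at a loose end, and we use only segments of positive slope. This is possible because any arc can be approximated by such a zigzag. Wherever an arc reverses its direction, we place a star with two arrows, possibly upside down. Finally we subdivide the remaining pieces of the arcs finely, and perturb so that no two points share a coordinate. All new vertices get capacity $1$. All the distances involved can be taken inverse polynomial.

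Call \emph{cluster} the union of the shaded rectangles of a star, of a port picture, or of a single remaining arrow. If the subdivision is fine enough, distinct clusters meet only in points of $\calP$, and a cluster contains only the points of its own picture. Then (1)--(3) are clear.

Suppose that $R(u,u')$ contains no third point and no free point. Its interior is connected, so it lies in one cluster, and $u,u'$ are points of that cluster. In a star, all comparable pairs are arrows. In a port picture, let $s$ and $s'$ denote loose ends near $(3,33)$ and $(7,35)$. The comparable pairs which are not arrows are $(\tau,\tau')$, $(\tau,s')$, $(s,\tau')$ and $(s,s')$. The rectangles of the first three contain a third point, and the last one does not lie in the cluster. This proves (4).
\end{proof}

\subsection{The Slice of a Network}

Fix a drawing of an unweighted network. Let $\dim V_u=c(u)+1$ if $u$ is a vertex, and $\dim V_u=1$ if $u$ is auxiliary. For $A\in\mathbb A$, we collect the components of the arrows into $u$ in a map $A^{\rm in}_u$ with target $V_u$, and those of the arrows out of $u$ in a map $A_u^{\rm out}$ with source $V_u$. Let $Y\subseteq\mathbb A$ be the set defined by the following conditions.
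\begin{enumerate}
\item[(a)] $A_{u,u'}=0$ unless $u\to u'$ is an arrow.
\item[(b)] $A_u^{\rm out}A_u^{\rm in}=0$ for every vertex $u$.
\item[(c)] $\rk A_u^{\rm in}\leq1$ and $\rk A_u^{\rm out}\leq1$ for every $u$.
\item[(d)] For every port, $\rk\begin{pmatrix}A_{o',\tau''}&A_{\tau,\tau''}\\A_{o',\tau'}&-A_{o,\tau'}A_{\tau,o}\end{pmatrix}\leq1$.
\end{enumerate}

\begin{prop}\label{equations}
Let $\epsilon>0$ be small. The set $Y$ is defined by the conditions $S_z=0$ for all free $z$, and $\rk S_z\leq1$ when $z$ is the center of a port or $z=u\pm(\epsilon,\epsilon)$ with $u\in\calP$.
\end{prop}
\begin{proof}
Assume first that $A$ satisfies (a) and (b). Then only two kinds of terms survive in \eqref{Sz}. One is $A_{u,u'}$, for an arrow whose rectangle contains $z$. The other is $-A_{o,\tau'}A_{\tau,o}$, for a port whose square contains $z$. So $S_z=0$ if $z$ is free. By Definition~\ref{drawing}(2) and (3), the nonzero part of $S_z$ at $u-(\epsilon,\epsilon)$ is $A_u^{\rm in}$, at $u+(\epsilon,\epsilon)$ it is $A_u^{\rm out}$, and at a center it is the matrix in (d).

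It remains to show that the vanishing of $S_z$ at all free points implies (a) and (b). For $y\in\calP$ let $y^+=y+(-\epsilon,\epsilon)$ and $y^-=y+(\epsilon,-\epsilon)$. By Definition~\ref{drawing}(2), the point $y^+$ is always free, and $y^-$ is free unless $y$ is the point $o$ of a port. We prove the following for all $u\prec u'$, by induction on the area of $R(u,u')$:
\begin{itemize}
\item $A_{y,u'}A_{u,y}=0$ whenever $u\to y\to u'$ are arrows and $y$ is a vertex;
\item $A_{u,u'}=0$ if $u\to u'$ is not an arrow.
\end{itemize}
No arrow joins two auxiliary points. So, by induction, the only terms of $S_z(u,u')$ which can be nonzero are $A_{u,u'}$ and those given by paths of two arrows. For $y$ as in the first claim we get
\[0=S_{y^+}(u,u')-S_{y^-}(u,u')=A_{y,u'}A_{u,y}.\]
For the second claim we choose a free point $z\in R(u,u')$. If $(u,u')=(\tau,\tau')$ for a port, we take $z=o^+$. Otherwise we take $z=y^+$ for a third point $y$ of the rectangle, or we use Definition~\ref{drawing}(4) if there is none. In each case $0=S_z(u,u')=A_{u,u'}$.
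\end{proof}

\subsection{The Resolution}

We first treat a single port. Let
\[Z_0=\{a_1a_2a_3=b_1b_2\}\subset\bbC^5.\]
This toric fourfold has a standard resolution $Z\to Z_0$, covered by three copies of $\bbC^4$. The $k$-th chart has coordinates $\zeta_k,\eta_k$ and $a_l$ for $l\neq k$, with
\[a_k=\zeta_k\eta_k,\qquad b_1=\zeta_k\prod_{l<k}a_l,\qquad b_2=\eta_k\prod_{l>k}a_l,\]
and the charts are glued by $\zeta_{k+1}=\eta_k^{-1}$. The resolution is an isomorphism outside the three $a_k$-axes. The fiber over a nonzero point of an axis is $\bbP^1$. The fiber over $0$ is a chain of two lines $D_1\cup D_2$, where $D_k$ joins the origins of the charts $k$ and $k+1$.

\begin{lemma}\label{port}
Let a torus act on $Z_0$ with weights $\alpha_k$ on $a_k$ and $\beta$ on $b_1$. The matrix of equivariant intersection numbers of $D_1$ and $D_2$ in $Z$ is
\[-(\alpha_2\alpha_3M_1+\alpha_1\alpha_3M_2+\alpha_1\alpha_2M_3).\]
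\end{lemma}
\begin{proof}
We may assume that the weights are independent. The weight of $\zeta_k$ is $\beta_k=\beta-\alpha_1-\dots-\alpha_{k-1}$, and the weight of $\eta_k$ is $-\beta_{k+1}$. By the localization formula,
\[D_1\cdot D_1=\frac{\beta_1\alpha_2\alpha_3}{-\beta_2}+\frac{-\beta_3\alpha_1\alpha_3}{\beta_2}=-\alpha_3(\alpha_1+\alpha_2).\]
In the same way $D_2\cdot D_2=-\alpha_1(\alpha_2+\alpha_3)$. The two lines meet at the origin of the second chart, where their common normal directions are $a_1$ and $a_3$. So $D_1\cdot D_2=\alpha_1\alpha_3$.
\end{proof}

For a vertex $u$, let $P_u\cong\bbP^{c(u)}$ be the space of lines $L_u\subset V_u$ if $u$ has an incoming arrow, and the space of hyperplanes $H_u\subset V_u$ otherwise. If $u$ has arrows of both kinds, then $\dim V_u=2$ and we set $H_u=L_u$. If $u$ is auxiliary, we set $L_u=V_u$ and $H_u=0$. Let $P=\prod_uP_u$, and identify $\xi_u$ with the hyperplane class of $P_u$. Then $\int$ is integration over $P$. An arrow $u\to u'$ gives a line bundle $\Hom(V_u/H_u,L_{u'})$ on $P$. Its first Chern class is $-\xi_u-\xi_{u'}$, where $\xi$ is zero for an auxiliary point.

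Conditions (a)--(c) say exactly that, for some point of $P$, each component of $A$ lies in the fiber of the corresponding line bundle. Consider a port. Its arrows $\tau\to o$, $o\to\tau'$ and $o'\to\tau''$ meet one terminal each. Let $a_k$ be the component of the one which meets the $k$-th terminal, and let $b_1=A_{o',\tau'}$ and $b_2=-A_{\tau,\tau''}$. Then (d) becomes $a_1a_2a_3=b_1b_2$.

Thus $Y$ is the image of a fiber bundle over $P$ with fiber $\bbC^E\times Z_0^n$, where $E$ is the number of edges. Replacing each $Z_0$ by $Z$, we obtain a smooth irreducible variety $X$ and a proper surjective map $\pi:X\to Y$.

\begin{prop}\label{resolution}
If the network is tight, then $\pi$ is a resolution which satisfies conditions (1)--(3) of Proposition~\ref{parity}. The intersection matrix of $\pi^{-1}(0)$ is $\pm\Gamma(\calN)$, and the Betti numbers of $\pi^{-1}(0)$ add up to $3^n\prod_u(c(u)+1)$.
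\end{prop}
\begin{proof}
For $A\in Y$, let $S$ be the set of vertices $u$ with $A_u^{\rm in}=0$ and $A_u^{\rm out}=0$. Every arrow meets a vertex, so $S$ is the set of all vertices only for $A=0$. If $u\notin S$, then $A$ determines the point of $P_u$. Hence $\pi^{-1}(A)$ is a bundle over $\prod_{u\in S}P_u$, whose fiber is a product of $n$ fibers of $Z\to Z_0$. This gives condition (1) and the Betti numbers. It also shows that $\pi$ is birational, because tightness forces every vertex to meet an arrow.

Let $\varepsilon_i\in\{0,1\}$ be the dimension of the fiber of $Z\to Z_0$ for the $i$-th port. Then
\[\varphi:=\dim\pi^{-1}(A)=c(S)+\sum_i\varepsilon_i.\]
Fix $S$ and $(\varepsilon_i)$, and let $\kappa$ be the codimension of the corresponding locus in $X$. The edges meeting $S$ contribute $e(S)$ to $\kappa$. The $i$-th port contributes at least $1$ if it has a terminal in $S$, and at least $2$ if $\varepsilon_i=1$. If all its terminals lie in $S$, then $\varepsilon_i=1$ and it contributes $3$. In all cases it contributes at least $\varepsilon_i+\delta_i(S)$, so
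\[\kappa-\varphi\geq\sigma(S).\]
If $S=\emptyset$ and $\varphi>0$, we have $\kappa\geq2\varphi>\varphi$. By tightness we conclude that $\kappa>\varphi$ whenever $A\neq0$ and $\varphi>0$. The image of the locus in $Y$ has codimension $\kappa+\varphi>2\varphi$, which is condition (2).

Tightness also gives $\dim P=E+2n$. Hence $\dim X=\dim P+E+4n=2(\dim P+n)$, which is condition (3).

The components of $\pi^{-1}(0)$ are the bundles over $P$ with fiber $\{0\}\times D_{k_1}\times\dots\times D_{k_n}$. To intersect two of them in $X$, we compute the equivariant intersection number in $\bbC^E\times Z^n$, substitute the Chern classes for the weights, and integrate over $P$. Each edge gives the factor $-\ell_e$. The $i$-th port gives the matrix of Lemma~\ref{port} with $\alpha_k=-\xi_{\tau_{ik}}$. By \eqref{fj}, the result is $(-1)^{E+n}\Gamma(\calN)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
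By Lemmas~\ref{weights} and~\ref{draw}, we may assume that $\calN$ is unweighted and has a drawing. Since $\sum_uc(u)=E+2n$, the number $N=\dim V$ is polynomial in the size of $\calN$. The set $Y=\pi(X)$ is irreducible, so it is a slice $Y_{x,w}$ by Proposition~\ref{equations} and Lemma~\ref{slice}. Now Propositions~\ref{resolution} and~\ref{parity} give the formula for $\ph_{x,w}$, and also
\begin{equation}\label{atone}
\ph_{x,w}(1)=3^n\prod_u(c(u)+1)-2^n+\nul_p\Gamma(\calN).
\end{equation}
Here the product runs over the vertices of the drawing. For $p=0$ the last term vanishes, and we get $h_{x,w}(1)$.
\end{proof}

\section{Networks and Computations}\label{sec3}

\subsection{A Hard Family of Matrices}

For a function $\phi:\{0,1,2\}^n\to\{0,1,-1\}$, let $H_\phi$ be the matrix $(\phi(s+s'))$, with rows and columns indexed by $s,s'\in\{0,1\}^n$.

\begin{lemma}\label{hard}
Let $\mathcal L$ be a language in $\PSPACE$. From a word $y$ one can compute in polynomial time a Boolean circuit for a nonzero function $\phi$ such that, over every field, $H_\phi$ has nullity $2$ if $y\in\mathcal L$ and nullity $0$ otherwise.
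\end{lemma}
\begin{proof}
Take a polynomial space machine for $\mathcal L$, and attach to its configurations a binary clock which is long enough for the computation on $y$. Let $F$ be the following partial map on bit strings. While the clock is not full, $F$ performs one step and advances the clock; halted configurations stay as they are. When the clock is full, $F$ returns to the initial configuration for $y$ and to time $0$ if the machine has accepted, and is undefined otherwise. Then $F$ has one cycle if $y\in\mathcal L$, and no cycle otherwise.

We replace $F$ by a partial map $g$ which changes exactly one bit at each step. Its states are triples $(a,b,i)$, where $a,b$ are strings and $i$ is a bit. If $i=0$ and $F(a)$ is undefined, so is $g$. If $i=0$ and $F(a)$ is defined, then $g$ flips the first bit of $b$ which differs from $F(a)$, or sets $i=1$ if there is none. If $i=1$, then $g$ flips the first bit of $a$ which differs from $b$, or sets $i=0$ if there is none. This takes $(a,a,0)$ to $(F(a),F(a),0)$ in one round, and the cycles of $g$ correspond bijectively to those of $F$.

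Let $Q$ be the matrix with $Q(s,g(s))=1$ and all other entries zero. A vector in the kernel of $1-Q$ is a function on the states which is constant along $g$ and vanishes where $g$ is undefined. So the nullity of $1-Q$ is the number of cycles.

Append one more bit to each state $s$. Let $s^0$ be the extension with an even number of ones, and $s^1$ the other one. Let $H$ be the symmetric matrix whose only nonzero entries, up to transposition, are
\[H(s^1,s^0)=1,\qquad H(s^1,g(s)^0)=-1.\]
Its two off-diagonal blocks are $1-Q$ and its transpose, so its nullity is as required. Each nonzero entry joins two strings which differ in exactly one bit. Such a pair of strings is determined by its sum, and no other pair has the same sum. Hence $H=H_\phi$ for a function $\phi$ which has a circuit of polynomial size.
\end{proof}

\subsection{Programming a Network}

\begin{prop}\label{program}
Given a prime $p$ and a Boolean circuit for a nonzero function $\phi:\{0,1,2\}^n\to\{0,1,-1\}$, one can construct a tight network $\calN$ with
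\[\Gamma(\calN)\equiv H_\phi\pmod p,\]
in time polynomial in $\log p$ and in the size of the circuit.
\end{prop}
\begin{proof}
We work over $\bbF_p$, and we represent weights by integers in $\{1,\dots,p\}$.

\emph{Step 1: the function to be computed.} For $t\in\{0,1,2\}$, let $N_t$ be the $2\times2$ matrix indexed by $s,s'\in\{0,1\}$ whose entry is $1$ if $s+s'=t$ and $0$ otherwise. Then
\[N_0=M_1,\qquad N_1=M_1-M_2+M_3,\qquad N_2=M_3.\]
Write this as $N_t=\sum_j\gamma(t,j)M_j$. Since $H_\phi=\sum_t\phi(t)N_{t_1}\otimes\dots\otimes N_{t_n}$, it is enough to achieve
\begin{equation}\label{target}
f_\calN(j)=\sum_{t\in\{0,1,2\}^n}\phi(t)\prod_i\gamma(t_i,j_i).
\end{equation}

\emph{Step 2: gates.} We build the network from bottom to top. In an assignment, we call an edge \emph{occupied} if it is given to its upper end. We put weights on the occupied state, so that $\ell_e=m\xi_{\rm upper}+\xi_{\rm lower}$. The edges crossing a horizontal line are called \emph{wires}. If there are $r$ of them, we identify the sets of occupied wires with the standard basis of $\bigwedge\bbF_p^r$. Summing over assignments, each horizontal layer of the network becomes a linear map, and stacking layers composes these maps.

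Call a vertex \emph{conservative} if its capacity is the number of its upper edges. Such a vertex imposes only that it has equally many occupied edges below and above. We use two gates on a pair of adjacent wires.

The first gate has a conservative vertex on each wire, joined by a rising edge of weight $m$. It moves a particle to the other wire with weight $m$, provided that this wire is empty, or else leaves the state unchanged. So it acts as $\bigwedge g$ for an elementary matrix $g$. Composing such gates, we obtain $\bigwedge g$ for all $g\in SL_2(\bbF_p)$. In particular we can swap two adjacent wires, up to signs.

The second gate is one conservative vertex with two lower and two upper edges. It fixes the empty and the doubly occupied state, and it acts on the other two states by the all-ones matrix. We have
\[\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\1&1\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\0&0\end{pmatrix}.\]
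Hence we can build the diagonal projector which kills the state where only the second wire is occupied, and fixes the other three. Conjugating it by signed swaps, in which the signs cancel, we obtain for any two wires $e,e'$ the projector onto the states satisfying the \emph{implication} ``if $e$ is occupied, then $e'$ is occupied''.

\emph{Step 3: variables.} A \emph{variable} with $d\geq2$ values is a group of $d$ consecutive wires. They start at a common vertex of capacity $d-1$ and end at a common vertex of capacity $1$. Exactly one of them is occupied, and it indicates the value. We can give a weight to each value by weighting the last edge of its wire.

We put the ports at the bottom. Each terminal has capacity $1$ and one wire going up, and the three wires of a port end at a common vertex of capacity $2$. In \eqref{fj}, the wires of the $i$-th port start occupied, except for the $j_i$-th.

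For each $i$ we introduce a variable with values $(t,j)$ and weights $\gamma(t,j)$. We impose that the value $(t,j)$ implies that the two wires of the $i$-th port other than the $j$-th are occupied. This forces $j=j_i$. We introduce a variable for every bit occurring in the Boolean circuit. For every logical gate we introduce a variable whose values are the rows of its truth table, and we impose that each row implies the corresponding values of the bits. Similarly, the value $(t,j)$ implies the values of the input bits which encode $t_i=t$. A last variable lists the possible values of the output bits, implies them, and has the encoded value of $\phi$ as its weight.

For given $j$ and $t$ there is exactly one way to satisfy all the implications, and its weight is the summand in \eqref{target}. So we have a network of polynomial size which satisfies \eqref{target}.

\emph{Step 4: tightness.} A \emph{null link} between $u$ and $u'$ is a pair of parallel edges with forms $p\xi_u+\xi_{u'}$ and $p\xi_{u'}+\xi_u$. When we add one, we increase $c(u)$ and $c(u')$ by $1$. The product of the two forms is $\xi_u\xi_{u'}$ modulo $p$, so $f_\calN$ does not change modulo $p$. We add a null link next to every edge, and three null links forming a triangle around every port. If necessary we add further ones, keeping the graph plane, until the null links connect all the vertices.

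Since $H_\phi\neq0$, the network of Step 3 has at least one assignment. We extend it by giving one edge of each null link to each end. Counting the units received by a set $S$ of vertices, we get
\begin{align*}
\sigma(S)={}&\#\{\text{edges meeting $S$ and given to a vertex outside $S$}\}\\
&+\sum_i\big(\delta_i(S)-\#\{\text{units given by the $i$-th port to $S$}\}\big).
\end{align*}
This is $0$ if $S$ is everything. Otherwise, let $S$ be nonempty and let $b$ be the number of ports with exactly two terminals in $S$. The sum over the ports is at least $-b$. Each null link with exactly one end in $S$ contributes $1$ to the first term. There is at least one such link by connectivity, and there are at least $2b$ of them in the triangles. Hence $\sigma(S)\geq\max(1,2b)-b>0$.
\end{proof}

\subsection{Hardness}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\mathcal L\in\PSPACE$ and let $y$ be a word. Lemma~\ref{hard}, Proposition~\ref{program} and Theorem~\ref{thmD} produce, in time polynomial in $|y|$ and $\log p$, permutations $x<w$ with
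\begin{equation}\label{final}
\ph_{x,w}(v)=h_{x,w}(v)+\begin{cases}2&\text{if }y\in\mathcal L,\\0&\text{if }y\notin\mathcal L.\end{cases}
\end{equation}
The constant term of $h_{x,w}$ is zero, and $h_{x,w}(1)$ is known from \eqref{atone}. All three claims follow.
\end{proof}

To pass to representations we recall some known results. Let $\rho_N=(N-1,\dots,1,0)$, and let $\lambda'$ denote the conjugate of a partition $\lambda$.

\begin{thm}\label{known}
Consider representations over an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item \textup{(Soergel \cite{Soe}; see \cite{Wil2} for this formulation.)} Let $p>N$, and set $\lambda_x=(p-1)\rho_N+x\rho_N$ for $x\in S_N$. For $GL_N$ we have $[\nabla(\lambda_x):L(\lambda_w)]=\ph_{x,w}(1)$.
\item \textup{(Donkin \cite{Don}.)} Let $\lambda,\mu$ be partitions of $r$. For $GL_r$ we have
\[[\nabla(\lambda):L(\mu)]=(T(\mu'):\nabla(\lambda')).\]
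If $\mu'$ is $p$-regular, this equals $[S^{\lambda'}:D^{\mu'}]$.
\item \textup{(Erdmann \cite{Erd}.)} Set $t(\nu)=p\nu+(p-1)\rho_r$. For all partitions $\lambda,\mu$ of $r$ we have $[\nabla(\lambda):L(\mu)]=[S^{t(\lambda')}:D^{t(\mu')}]$.
\end{enumerate}
\end{thm}

Recall also that $[\nabla(\lambda):L(\mu)]$ is the same for all groups $GL_N$ such that $\lambda$ and $\mu$ have at most $N$ parts.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The permutations in \eqref{final} lie in $S_N$, with $N$ bounded by a polynomial in $|y|$ and $\log p$. So we can first choose a prime $p$ of size polynomial in $|y|$ for which $p>N$. The partitions $\lambda_x$ and $\lambda_w$ have size $r=pN(N-1)/2$. By Theorem~\ref{known}(1), we have $y\in\mathcal L$ if and only if
\[[\nabla(\lambda_x):L(\lambda_w)]\geq h_{x,w}(1)+1.\]
By Theorem~\ref{known}(3), this multiplicity is a decomposition number of a symmetric group of polynomial degree. This proves hardness.

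For the upper bound, by Theorem~\ref{known}(2) it is enough to treat $GL_r$. Let $V$ be its natural module. The module $L(\lambda)$ is the image of the composition of the natural maps
\[\textstyle\bigotimes_iD^{\lambda_i}V\longrightarrow\bigotimes_i\bigwedge^{\lambda'_i}V\longrightarrow\bigotimes_iS^{\lambda_i}V,\]
where $D^a$ denotes a divided power. So $\dim L(\lambda)_\mu$ is the rank over $\bbF_p$ of a matrix of exponential size, whose entries are computable in polynomial space. Ranks can be computed in space polylogarithmic in the size of the matrix \cite{Mul}. Hence the numbers $\dim L(\lambda)_\mu$ are computable in polynomial space. They form a unitriangular matrix, and the decomposition matrix is the Kostka matrix times its inverse. The entries of the inverse are alternating sums over chains in the dominance order. Such chains have length at most $r^2$, so these sums are computable in polynomial space.
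\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
If a function has a signed formula, then deciding whether it exceeds a given integer is in $\PP$. If it has a positive formula, then deciding whether it is nonzero is in $\NP$. Together with Theorems~\ref{thmA} and~\ref{thmB}, this proves (1), (2) and the last claim.

For (3), recall that for any $GL_r$-module $M$ the coefficient of $\operatorname{ch}\nabla(\mu)$ in $\operatorname{ch}M$ is
\[\sum_{z\in S_r}\operatorname{sgn}(z)\dim M_{\mu+\rho_r-z\rho_r}.\]
A signed formula for the weight multiplicities of tilting modules would therefore give one for $(T(\mu'):\nabla(\lambda'))=[\nabla(\lambda):L(\mu)]$. A signed formula for the weight multiplicities of simple modules would give one for the inverse of the decomposition matrix. Summing over chains as above, it would give one for the decomposition matrix itself. In both cases Theorem~\ref{thmB} implies $\PP=\PSPACE$.
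\end{proof}

\subsection{The smallest example}

Let $\calN$ be a cycle with four vertices of capacity $1$, with no weights and no ports. It is tight, and $\Gamma(\calN)$ is the $1\times1$ matrix
\[\int(\xi_1+\xi_2)(\xi_2+\xi_3)(\xi_3+\xi_4)(\xi_4+\xi_1)=2.\]
It can be drawn without subdivision on the points $(0,0)$, $(1,2)$, $(2,1)$ and $(3,3)$. Then $N=8$, and $Y$ is an eight-dimensional variety of quadruples of $2\times2$ matrices of rank at most one. The fiber $\pi^{-1}(0)$ is $(\bbP^1)^4$, and Proposition~\ref{parity} gives
\[h_{x,w}(v)=(1+v^2)^4-1,\qquad {}^2h_{x,w}(v)=(1+v^2)^4.\]
This is the Kashiwara--Saito singularity \cite{KS}, with its well-known $2$-torsion.

\end{document}
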